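\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Linear stability and instability of gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a four-dimensional ALF or AF gravitational instanton, whose circle symmetry at infinity extends to a Killing field, is linearly stable if and only if it is locally hyperk\"ahler. In particular, the non-Hermitian instantons of Li and Sun are unstable. We also prove that every non-flat stationary AF Ricci-flat manifold has a negative mode, in every dimension $n\geqslant4$. Without the Killing field, we rule out strict stability. The proofs rest on a Weitzenb\"ock formula which writes the product of a selfdual and an anti-selfdual harmonic form as the linearized Ricci curvature of an explicit tensor.
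\end{abstract}

\section*{Introduction}

For Ricci-flat four-manifolds, \emph{stability} is expected to single out special holonomy. A parallel spinor makes the Lichnerowicz Laplacian nonpositive \cite{wan91,dww05}, and all known stable examples are locally hyperk\"ahler. The converse cannot yet be tested on closed manifolds, where no Ricci-flat metric of generic holonomy is known; see \cite{ss25}. It can be tested on \emph{gravitational instantons}. For these, a positive eigenvalue of the Lichnerowicz Laplacian is a growing mode of the linearized Ricci flow. It is also a \emph{negative mode} of the Euclidean action, which is how the question first arose.

Gross, Perry and Yaffe \cite{gpy82} found such a mode on the Riemannian Schwarzschild metric, and Young \cite{you83} found one on Taub-bolt. Biquard and Ozuch \cite{bo23} then proved the instability of all conformally K\"ahler instantons that are not half-flat, which at the time covered every known example. Since then, Li and Sun \cite{ls25} have constructed toric instantons with arbitrarily large second Betti number which are not conformally K\"ahler. \\

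\noindent\textbf{Question 1} (Classification of stable instantons)\textbf{.} \textit{Is every linearly stable ALF or AF gravitational instanton locally hyperk\"ahler? In particular, are the instantons of \cite{ls25} unstable?} \\

\noindent\textbf{Question 2} (Negative modes of black holes)\textbf{.} \textit{Does every non-flat stationary AF Ricci-flat manifold, of any dimension, have a negative mode?} \\

Black hole thermodynamics predicts a positive answer to Question 2. Scaling makes asymptotically flat vacuum black holes thermodynamically unstable, and this should produce a negative mode \cite{rea01,dfmrs10}. Hollands and Wald \cite{hw13} established a Lorentzian counterpart for black branes. For Riemannian metrics in dimension $n\geqslant5$, the rigorous results we know of concern the Schwarzschild--Tangherlini metrics; see \cite{del26} and its references.

In this paper we answer Question 2. We also answer Question 1 for stationary instantons, a class which contains all of the examples above. Our starting point is the method of Naff and Ozuch \cite{no25}, which builds on \cite{chi04,hm11}. They view traceless $2$-tensors as sections of $\Lambda^-\otimes\Lambda^+$, and destabilize a soliton by composing a harmonic form with the K\"ahler form. We have no K\"ahler form, and we compose instead the two harmonic forms $(dK)^-$ and $(dK)^+$ of a Killing field $K$.

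\subsection*{Stability and instability in dimension four}

We use the description of the end from \cite{bg23}, extended to all dimensions $n\geqslant4$. Let $N^{n-1}$ be a closed connected manifold with a vector field $\xi$, a $1$-form $\eta$ and a symmetric $2$-tensor $\gamma\geqslant0$ such that
\[
\eta(\xi)=1,\qquad \ker\gamma=\R\xi,\qquad \Lie_\xi\eta=0,\qquad \Lie_\xi\gamma=0 .
\]
If $n\geqslant5$ we also require $d\eta=0$. An \emph{instanton} is a complete, connected, oriented, Ricci-flat manifold $(M^n,g)$ which outside a compact set is diffeomorphic to $(r_0,\infty)\times N$, in such a way that for some $q>\frac{n-3}{2}$ and all $j\geqslant0$,
\begin{equation}\label{eq:end}
|\nabla^j(g-g_0)|_{g_0}=O(r^{-q-j}),\qquad g_0:=dr^2+r^2\gamma+\eta^2 .
\end{equation}
The orbits of $\xi$ need not close. The instanton is \emph{AF} if $g_0$ is the flat metric of $(\R^{n-1}\times\R)/\mathbb Z$, where the generator rotates the first factor and translates the second, and $\xi$ is the unit field along the second factor. For $n=4$ the definition also includes ALF ends of cyclic type. An instanton is \emph{stationary} if it has a Killing field $K$ with $|K-\xi|\to0$ at infinity.

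Let $L=\Delta+2\Rm$ be the Lichnerowicz Laplacian on symmetric $2$-tensors. We call $g$ \emph{linearly stable} if $\langle Lh,h\rangle_{L^2}\leqslant0$ for all compactly supported $h$, and \emph{linearly unstable} otherwise. A tensor is \emph{TT} if its trace and divergence vanish. A Ricci-flat four-manifold is \emph{half-flat} if $W^+=0$ or $W^-=0$, that is, if it is locally hyperk\"ahler.

\begin{theorem}[Stability of stationary instantons]\label{thm:four}
Let $(M^4,g)$ be a stationary instanton.
\begin{enumerate}
\item If $g$ is half-flat, then it is linearly stable.
\item Otherwise $g$ is linearly unstable, and there is a nonzero TT tensor $h\in L^2$ with $Lh=\mu h$ and $\mu>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) is classical, and the new statement is (2). It applies to every toric ALF or AF instanton, hence to those of \cite{ls25}. It also gives a uniform proof for the Schwarzschild, Kerr, Taub-bolt and Chen--Teo metrics. See Table \ref{tab} in Appendix \ref{app:table}.
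\end{remark}

\subsection*{Instability of black holes in all dimensions}

When the circle bundle at infinity is flat, the half-flat exceptions disappear.

\begin{theorem}[Instability of Riemannian black holes]\label{thm:all}
Let $(M^n,g)$, $n\geqslant4$, be a stationary instanton with $d\eta=0$. Unless $K$ is parallel, there is a nonzero TT tensor $h\in L^2$ with $Lh=\mu h$ and $\mu>0$. In particular, every non-flat stationary AF instanton is linearly unstable.
\end{theorem}

\begin{remark}
No assumption is made on the topology, on the zeros of $K$, or on further symmetries, and $g$ need not be static.
\end{remark}

\subsection*{Instantons without symmetry}

If the symmetry at infinity does not extend, it produces a neutral direction.

\begin{theorem}\label{thm:nosym}
Let $(M^n,g)$ be any instanton. Assume that $g$ is not half-flat if $n=4$, and that it has no nonzero parallel vector field if $n\geqslant5$. Then there is a nonzero TT tensor $h\in L^2$ with $Lh=\mu h$ and $\mu\geqslant0$.
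\end{theorem}

We do not exclude $\mu=0$ here, so Question 1 remains open for non-stationary instantons, of which we know no example. We also do not treat ALE ends or ALF ends of dihedral type.

\begin{conjecture}
In Theorem \ref{thm:nosym}, one can take $\mu>0$ when $n=4$.
\end{conjecture}

\section{The Weitzenb\"ock formula for Killing fields}

This section states the identity on which everything else depends. It is derived in Appendix \ref{app:weitz}. Throughout, $(M^n,g)$ is Ricci-flat, and we use the following notation and standard facts.
\begin{itemize}
\item We write $\Delta=\tr\nabla^2$ and $\Rm(h)_{ij}=R_{ipjq}h_{pq}$, with the sign for which $\Rm(g)=\Ric$. Vector fields are identified with $1$-forms, and all norms are full tensor norms.
\item The Bianchi operator is $\beta h=\dv h-\frac12d\tr h$. The operator
\[
Ph:=Lh-\Lie_{\beta h}\,g
\]
is $-2$ times the linearization of the Ricci curvature \cite[Theorem 1.174]{bes87}. For every vector field $Y$ and symmetric $2$-tensor $h$,
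\begin{gather}
P(\Lie_Yg)=0,\qquad \beta(\Lie_Yg)=\Delta Y,\qquad \tr Lh=\Delta\tr h,\qquad \dv Lh=\Delta\dv h,\label{eq:gauge}\\
\tr Ph=\Delta\tr h-2\dv\beta h=2(\Delta\tr h-\dv\dv h).\label{eq:trP}
\end{gather}
\item Two $2$-forms compose to the symmetric tensor $(A\circ B)_{ij}=\frac12(A_{ip}B_{jp}+A_{jp}B_{ip})$. If $n=4$, this identifies $\Lambda^-\otimes\Lambda^+$ with the traceless symmetric $2$-tensors, and $A\circ A=\frac14|A|^2g$ for $A\in\Lambda^\pm$.
\item To a Killing field $K$ we attach
\[
V:=|K|^2,\qquad F_{ij}:=\nabla_iK_j,\qquad T:=F\circ F-\tfrac14|F|^2g .
\]
The $2$-form $F$ is closed and coclosed, an observation due to Papapetrou \cite{pap66}, and $T$ is its Maxwell stress tensor. One has
\begin{equation}\label{eq:killing}
\Delta V=2|F|^2,\qquad \dv T=0,\qquad 4\tr T=(4-n)|F|^2,\qquad 4T(K,K)=|\nabla V|^2-V|F|^2 .
\end{equation}
\end{itemize}

\begin{proposition}\label{prop:weitz}
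Let $K$ be a Killing field on a Ricci-flat manifold $(M^n,g)$, and let $c=\frac{3}{2(n-1)}$. Then
\begin{equation}\label{eq:main}
P\big(K\otimes K-cVg\big)=4T+\frac{n-4}{2(n-1)}\big((\Delta V)g-\nabla^2V\big),
\end{equation}
and both sides are traceless. If $n=4$ and $F=F^++F^-$ is the splitting into selfdual and anti-selfdual parts, then $T=2F^-\circ F^+$, so that
\begin{equation}\label{eq:main4}
P\big(K\otimes K-\tfrac12Vg\big)=8\,F^-\circ F^+ .
\end{equation}
\end{proposition}

In \cite{no25} one factor of the composition is parallel, and the product is an eigentensor. Products of two non-parallel harmonic forms are used as test tensors in \cite[Proposition 6.3]{ozu26}, where an orientation-reversing isometry supplies the sign of the second variation. In general that sign is unclear. Formula \eqref{eq:main4} lets us test $L$ on a \emph{preimage} of $F^-\circ F^+$, and we will see that the maximum principle then decides the sign.

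\section{Stability of half-flat instantons}

In this section $n=4$. We first recall why half-flat metrics are stable, and then show how a Killing field detects them.

\subsection{The spectrum of a half-flat metric}

Let $S$ be a section of $\Lambda^-\otimes\Lambda^+$, let $k$ be the corresponding traceless symmetric tensor, and let $u$ be a function. The Weitzenb\"ock formula of \cite[Section 1]{no25}, for a Ricci-flat metric with constant potential, reads
\begin{equation}\label{eq:no}
L(ug+k)=(\Delta u)g+\tr\big(\Delta_H^LS+SW^+\big).
\end{equation}
Here $\tr$ is the linear extension of $A\otimes B\mapsto A\circ B$, and $\Delta^L_H$ is the nonpositive Hodge Laplacian on $\Lambda^+$-valued $2$-forms. For compactly supported $S$ it satisfies $\langle\tr\Delta_H^LS,k\rangle_{L^2}\leqslant0$.

\begin{proof}[Proof of Theorem \ref{thm:four} (1)]
Choose the orientation for which $W^+=0$. By \eqref{eq:gauge}, $L$ preserves traceless tensors. Hence \eqref{eq:no} gives $\langle Lh,h\rangle_{L^2}\leqslant-4\|\nabla u\|_{L^2}^2$ for every compactly supported $h=ug+k$.
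\end{proof}

\subsection{Killing fields and selfduality}

\begin{lemma}\label{lem:half}
Let $K\not\equiv0$ be a Killing field on a connected oriented Ricci-flat four-manifold. If $F^+\equiv0$, then $W^+\equiv0$. The same holds with the opposite orientation.
\end{lemma}

\begin{proof}
For a Killing field, $\nabla_ZF$ is a nonzero multiple of the curvature operator applied to $Z\wedge K$. Since $\Ric=0$, its selfdual part is a nonzero multiple of $W^+\big((Z\wedge K)^+\big)$. Where $K\neq0$, the forms $(Z\wedge K)^+$ span $\Lambda^+$. So $W^+$ vanishes on the dense set $\{K\neq0\}$.
\end{proof}

\section{Instability of stationary instantons}

Let $(M^n,g)$ be an instanton. Decreasing $q$, we assume from now on that $\frac{n-3}2<q<n-3$. We extend $r$ to a smooth positive function on $M$, and extend $\xi$ and
\[
X:=r\,\partial_r
\]
to smooth vector fields. For a tensor $A$, the notation $A=O(r^{-p})$ will mean that $|\nabla^jA|\leqslant C_jr^{-p-j}$ for every $j\geqslant0$.

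For the model metric, $\xi$ is a unit Killing field dual to $\eta$. Its covariant derivative is $\frac12d\eta$, which is $O(r^{-2})$ if $n=4$ and vanishes otherwise. Moreover $\frac12\Lie_Xg_0=g_0-\eta^2$. By \eqref{eq:end}, the metric $g$ therefore satisfies
\begin{equation}\label{eq:asym}
\Rm=O(r^{-2}),\qquad \nabla\xi=O(r^{-1-q}),\qquad X=O(r),\qquad \tfrac12\Lie_Xg=g-\eta^2+O(r^{-q}).
\end{equation}
The hypersurface $\{r=R\}$ has area $O(R^{n-2})$, and $2q>n-3$. Functions that are $O(r^{-2-2q})$ are thus integrable, and
\begin{equation}\label{eq:ibp}
\int_M\dv Z=0\qquad\text{for every vector field } Z=O(r^{-1-2q}).
\end{equation}
We fix cutoff functions $0\leqslant\chi_R\leqslant1$, equal to $1$ on $\{r\leqslant R\}$ and supported in $\{r\leqslant2R\}$, with $|\nabla\chi_R|\leqslant C/R$.

\subsection{Linear analysis on an instanton}

The next two lemmas are standard in nature, and do not assume that $g$ is stationary.

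\begin{lemma}\label{lem:L2}
The following hold on any instanton.
\begin{enumerate}[\upshape(a)]
\item If a tensor $w\in L^2$ satisfies $\Delta w=\mu w$ with $\mu\geqslant0$, then $w=0$.
\item The vector fields $\Delta Y$, with $Y\in C_c^\infty$, are dense in $L^2$.
\item Every smooth closed $1$-form in $L^2$ is exact.
\item If $g$ is linearly unstable, there is a nonzero TT tensor $h\in L^2$ with $Lh=\mu h$ and $\mu>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The tensor $w$ is smooth, and $\int|\nabla(\chi_Rw)|^2+\mu\chi_R^2|w|^2=\int|\nabla\chi_R|^2|w|^2\to0$. So $w$ is parallel, and it vanishes because the volume is infinite.

(b) An $L^2$ field orthogonal to every $\Delta Y$ is harmonic, hence zero by (a).

(c) Subtract from the form its $L^2$-projection onto the closure of $dC_c^\infty$. The remainder is weakly closed and coclosed. Since $\Ric=0$, it is in the kernel of $\Delta$, so it vanishes by (a). The form is thus an $L^2$-limit of exact forms. It pairs to zero with every closed compactly supported $(n-1)$-form, and is exact by Poincar\'e duality.

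(d) Since $\Rm$ tends to zero at infinity, $L$ is a relatively compact perturbation of the self-adjoint operator $\Delta\leqslant0$. Its positive spectrum therefore consists of eigenvalues, and it is nonempty by assumption. If $Lh=\mu h$ with $\mu>0$ and $h\in L^2$, then $\nabla h\in L^2$. By \eqref{eq:gauge}, part (a) applies to $\tr h$ and $\dv h$.
\end{proof}

\begin{lemma}\label{lem:K}
There is a unique vector field $K$ with $\Delta K=0$ and $|K-\xi|\to0$. It satisfies $K-\xi=O(r^{-q})$, and consequently
\begin{equation}\label{eq:Kdecay}
K\otimes K=\eta^2+O(r^{-q}),\qquad |K|^2=1+O(r^{-q}),\qquad \nabla K=O(r^{-1-q}).
\end{equation}
\end{lemma}

\begin{proof}
The difference of two such fields has subharmonic squared norm tending to zero, which gives uniqueness.

For existence, note that $\Delta r^{-q}=-\big(q(n-3-q)+o(1)\big)r^{-2-q}$. Fix $R$ so that the coefficient in parentheses is bounded below by a positive constant on $\{r\geqslant R\}$. Let $v$ solve $\Delta v=-1$ on $\{r\leqslant R\}$ with zero boundary values. Set $w=R^{-q}+\epsilon v$ on $\{r\leqslant R\}$ and $w=r^{-q}$ elsewhere. For small $\epsilon>0$, the outward derivative of $w$ jumps down across $\{r=R\}$. Hence $-\Delta w\geqslant\delta r^{-2-q}$ on $M$ in the sense of distributions, for some $\delta>0$.

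Let $Y_j$ solve $\Delta Y_j=-\Delta\xi$ on $\{r\leqslant j\}$ with zero boundary values. Since $\Delta\xi=O(r^{-2-q})$, Kato's inequality and the maximum principle give $|Y_j|\leqslant Cw$, with $C$ independent of $j$. A subsequence converges to a field $Y$ with $|Y|\leqslant Cr^{-q}$, and $K=\xi+Y$ is harmonic.

It remains to bound the derivatives of $Y$ at a point $p$ with $\rho=r(p)$ large. By \eqref{eq:asym}, $\exp_p$ is a local diffeomorphism on a ball of radius comparable to $\rho$. On that ball, the pullback of $\rho^{-2}g$ is Ricci-flat with uniformly bounded geometry. Interior Schauder estimates there give $Y=O(r^{-q})$.
\end{proof}

Killing fields are harmonic. On a stationary instanton, the Killing field $K$ is therefore the field of Lemma \ref{lem:K}, and it satisfies \eqref{eq:Kdecay}.

\subsection{A criterion for instability}

The tensor in Proposition \ref{prop:weitz} does not decay, because it changes the length of $\xi$ at infinity. A homothety changes this length too, and it preserves Ricci-flatness. We cancel one against the other, which is our version of the scaling argument of \cite{dfmrs10,hw13}. A gauge-corrected homothety is also used on ALE spaces in \cite{bh23}.

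\begin{proposition}\label{prop:crit}
Let $(M^n,g)$ be a stationary instanton, and set
\begin{equation}\label{eq:I}
\I:=(n-5)\int_M|F|^2+\frac{3(n+2)}{4(n-1)}\int_M|\nabla V|^2 .
\end{equation}
If $\I>0$, then $g$ is linearly unstable. When $n=4$, one has $\I=4\int_MT(K,K)$.
\end{proposition}

\begin{proof}
For a vector field $Y\in C_c^\infty$, to be chosen below, define
\[
h:=K\otimes K-c(V-1)g-g+\tfrac12\Lie_Xg+\Lie_Yg .
\]
By \eqref{eq:asym} and \eqref{eq:Kdecay}, $h=O(r^{-q})$. Since $P$ annihilates $g$ and all Lie derivatives of $g$, Proposition \ref{prop:weitz} gives
\begin{equation}\label{eq:Ph}
Ph=4T+\frac{n-4}{2(n-1)}\big((\Delta V)g-\nabla^2V\big),\qquad \tr Ph=0 .
\end{equation}
In Steps 1 and 2, every integration by parts is an instance of \eqref{eq:ibp}.

\smallskip
\emph{Step 1: $\langle Ph,h\rangle_{L^2}=\I$.} Integrating by parts twice, and using \eqref{eq:trP} and \eqref{eq:Ph},
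\[
\int_M\big\langle(\Delta V)g-\nabla^2V,h\big\rangle=\int_M(V-1)(\Delta\tr h-\dv\dv h)=0 .
\]
Next, $T=O(r^{-2-2q})$ is divergence-free and $X=O(r)$, so $T$ is $L^2$-orthogonal to $\Lie_Xg$ and to $\Lie_Yg$. With the formula for $\tr T$ in \eqref{eq:killing}, this leaves
\begin{equation}\label{eq:step1}
\langle Ph,h\rangle_{L^2}=4\int_MT(K,K)+(n-4)\int_M\big(1+c(V-1)\big)|F|^2 .
\end{equation}
Write $E=\int|F|^2$ and $D=\int|\nabla V|^2$. From $\Delta V=2|F|^2$ we get $\int(V-1)|F|^2=-\frac12D$. The last identity of \eqref{eq:killing} then gives $4\int T(K,K)=\frac32D-E$. Therefore
\[
\langle Ph,h\rangle_{L^2}=\tfrac32D-E+(n-4)\Big(E-\frac{3}{4(n-1)}D\Big)=\I .
\]
For $n=4$, \eqref{eq:step1} proves the last assertion of the proposition.

\smallskip
\emph{Step 2: choice of gauge.} By \eqref{eq:trP} and \eqref{eq:Ph}, we have $\Delta\tr h=2\dv\beta h$. Multiplying by $\tr h$ and integrating gives $\|d\tr h\|_{L^2}^2=2\langle\beta h,d\tr h\rangle_{L^2}$, so $\|d\tr h\|_{L^2}\leqslant2\|\beta h\|_{L^2}$. Since $L h=Ph+\Lie_{\beta h}g$ and $\dv h=\beta h+\frac12d\tr h$,
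\[
\langle Lh,h\rangle_{L^2}=\I-2\|\beta h\|^2_{L^2}-\langle\beta h,d\tr h\rangle_{L^2}\geqslant\I-4\|\beta h\|_{L^2}^2 .
\]
By \eqref{eq:gauge}, $\beta h=\beta_0+\Delta Y$, where $\beta_0=O(r^{-1-q})$ lies in $L^2$ and does not depend on $Y$. If $\I>0$, Lemma \ref{lem:L2} (b) lets us choose $Y$ with $4\|\beta h\|_{L^2}^2<\I$. Then $\langle Lh,h\rangle_{L^2}>0$.

\smallskip
\emph{Step 3: cutting off.} We have
\[
\langle L(\chi_Rh),\chi_Rh\rangle_{L^2}=\int_M\chi_R^2\langle Lh,h\rangle-\int_M|\nabla\chi_R|^2|h|^2 .
\]
As $R\to\infty$, the first term tends to $\langle Lh,h\rangle_{L^2}>0$, because $\langle Lh,h\rangle=O(r^{-2-2q})$. The second is at most $CR^{n-3-2q}$ and tends to zero. So $g$ is linearly unstable.
\end{proof}

\begin{remark}
On a multi-Taub--NUT metric $U\,dx^2+U^{-1}\theta^2$, the tensor $K\otimes K-\frac12Vg$ is a multiple of the variation that adds a constant to $U$. There $T=0$ and $\I=0$, so the criterion is exactly borderline on these stable examples.
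\end{remark}

\subsection{The Ernst potentials}

For $n\geqslant5$ both terms in \eqref{eq:I} are nonnegative. For $n=4$ they compete, and we use the potentials of the harmonic forms $F^\pm$. Up to normalization these are the Ernst potentials \cite{ern68,gh79}, to which the maximum principle is also applied in \cite{aadns23}.

\begin{lemma}\label{lem:ernst}
Let $(M^4,g)$ be a stationary instanton. If neither $F^+$ nor $F^-$ vanishes identically, then $\I>0$.
\end{lemma}

\begin{proof}
Since $F$ is closed and coclosed, so are $F^+$ and $F^-$. Both are invariant under the flow of $K$. By Cartan's formula the $1$-forms $\iota_KF^\pm$ are closed. They are $O(r^{-1-q})$, so Lemma \ref{lem:L2} (c) provides functions $u_\pm$ with
\[
du_\pm=\iota_KF^\pm .
\]
The hypersurfaces $\{r=R\}$ are connected and have diameter $O(R)$. Hence $u_\pm$ has a limit at infinity, and after subtracting it, $u_\pm=O(r^{-q})$. Since $F^\pm$ is coclosed,
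\[
\Delta u_\pm=\nabla_j(K_iF^\pm_{ij})=F_{ji}F^\pm_{ij}=-|F^\pm|^2 .
\]
Thus $u_+$ is superharmonic, nonconstant and tends to zero at infinity. By the strong maximum principle, $u_+>0$ on $M$. Using Proposition \ref{prop:crit}, the identity $T=2F^-\circ F^+$ and \eqref{eq:ibp}, we conclude that
\[
\I=8\int_M\langle\nabla u_+,\nabla u_-\rangle=8\int_Mu_+\,|F^-|^2>0 .\qedhere
\]
\end{proof}

The two instability theorems now follow.

\begin{proof}[Proof of Theorem \ref{thm:four} (2)]
If $g$ is not half-flat, then neither $F^+$ nor $F^-$ vanishes identically, by Lemma \ref{lem:half}. Lemma \ref{lem:ernst} gives $\I>0$. We conclude with Proposition \ref{prop:crit} and Lemma \ref{lem:L2} (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Suppose that $F\not\equiv0$. As in the previous proof, it suffices to show that $\I>0$. If $n\geqslant5$, this follows from \eqref{eq:I}, since $\Delta V=2|F|^2$ forces $V$ to be nonconstant.

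Let $n=4$. On the end, write the $1$-form $K$ as $\eta+a$ with $a=O(r^{-q})$. Since $d\eta=0$, the form $\eta\wedge da$ is exact, and
\[
\int_{\{r\leqslant R\}}dK\wedge dK=\int_{\{r=R\}}a\wedge da=O(R^{1-2q})\longrightarrow0 .
\]
Hence $\|F^+\|_{L^2}=\|F^-\|_{L^2}$. Neither form vanishes identically, and Lemma \ref{lem:ernst} applies.

It remains to see that an AF instanton on which $K$ is parallel is flat. The leaves of $K^\perp$ are complete, totally geodesic and Ricci-flat, and $g$ is locally the product of a leaf with a line. This settles the case $n=4$, where the leaves have dimension three.

If $n\geqslant5$, then $q>1$. Lift the end to $\{|x|>r_0\}\times\R$, with coordinates $(x,\tau)$. There $K=d\tau'$ for a function $\tau'$ with $d\tau'-d\tau=O(r^{-q})$. For large $r$, a level set of $\tau'$ is a graph over the variable $x$, and its induced metric is asymptotically Euclidean. It embeds in $M$, because the deck transformation shifts $\tau'$ by the same nonzero constant as $\tau$. The leaf containing it has asymptotic volume ratio at least one, so it is flat by the Bishop--Gromov theorem. Then $g$ is flat on an open set, and hence everywhere by analyticity.
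\end{proof}

\section{Neutral modes of non-stationary instantons}

We finally drop the symmetry assumption. The harmonic field of Lemma \ref{lem:K} still exists, and we consider its failure to be Killing.

\begin{proof}[Proof of Theorem \ref{thm:nosym}]
Let $K$ be given by Lemma \ref{lem:K}, and let $h=\Lie_Kg$. By \eqref{eq:Kdecay}, $h=O(r^{-1-q})$ lies in $L^2$. By \eqref{eq:gauge}, $\beta h=\Delta K=0$ and $Ph=0$, so $Lh=0$. The trace of $h$ is then an $L^2$ harmonic function, and it vanishes by Lemma \ref{lem:L2} (a). Together with $\beta h=0$, this shows that $h$ is TT.

If $h\neq0$, the theorem holds with $\mu=0$. If $h=0$, the instanton is stationary, and we apply Theorem \ref{thm:four} (2) when $n=4$ and Theorem \ref{thm:all} when $n\geqslant5$.
\end{proof}

\appendix

\section{Table of instantons}\label{app:table}

Table \ref{tab} lists the main known families of instantons in the sense of \eqref{eq:end}. All of them are stationary.

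\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|c|}
\hline
\textbf{Name} & $n$ & \textbf{End} & \textbf{Type} & \textbf{Stab.} & \textbf{Stab. Ref.}\\ \hline
Flat $(\R^3\times\R)/\mathbb Z$ & 4 & AF & HF & S & -- \\ \hline
Multi-Taub--NUT & 4 & ALF & HF & S & \cite{wan91,dww05}\\ \hline
Schwarzschild & 4 & AF & CK & U & \cite{gpy82}\\ \hline
Taub-bolt & 4 & ALF & CK & U & \cite{you83,bo23}\\ \hline
Kerr & 4 & AF & CK & U & \cite{bo23}\\ \hline
Chen--Teo \cite{ct11} & 4 & AF & CK & U & \cite{bo23}\\ \hline
Li--Sun \cite{ls25} & 4 & AF & & U & this paper\\ \hline
Schwarzschild--Tangherlini & $\geqslant5$ & AF & & U & see \cite{del26}\\ \hline
Myers--Perry \cite{mp86} & $\geqslant5$ & AF & & U & this paper\\ \hline
\end{tabular}
\medskip
\caption{HF $=$ half-flat, CK $=$ conformally K\"ahler but not half-flat, S $=$ stable, U $=$ unstable.}
\label{tab}
\end{table}

Two comments on the table:
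\begin{enumerate}[(i)]
\item Kerr and Myers--Perry refer to the smooth Riemannian members of these families, which have imaginary rotation parameters.
\item The statements in \cite{wan91,dww05} concern closed manifolds. The underlying identity is local, as is \eqref{eq:no}.
\end{enumerate}

\section{Weitzenb\"ock formulae}\label{app:weitz}

We derive \eqref{eq:killing} and Proposition \ref{prop:weitz}. Let $K$ be a Killing field on a Ricci-flat manifold.

\subsection{Classical identities}

The tensor $F$ is skew, and the Bochner formulae for Killing fields read
\begin{equation}\label{eq:bochner}
\Delta K=0,\qquad \nabla_KK=\iota_KF=-\tfrac12dV,\qquad \tfrac12\nabla^2V=F\circ F-\Rm(K\otimes K).
\end{equation}
The form $F$ is exact, and the first identity says that it is coclosed. The second gives $(F\circ F)(K,K)=\frac14|\nabla V|^2$, and the trace of the third gives $\Delta V=2|F|^2$. Since $F$ is coclosed and closed,
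\[
\nabla_i(F_{ip}F_{jp})=\tfrac12F_{ip}(\nabla_iF_{jp}+\nabla_pF_{ij})=-\tfrac12F_{ip}\nabla_jF_{pi}=\tfrac14\nabla_j|F|^2 ,
\]
so $\dv T=0$. As $\tr(F\circ F)=|F|^2$, this proves \eqref{eq:killing}.

\subsection{The formula for $K\otimes K$}

\begin{proof}[Proof of Proposition \ref{prop:weitz}]
We compute each term in turn.
\begin{enumerate}
\item Since $\Delta K=0$, we have $\Delta(K\otimes K)=2F\circ F$. With \eqref{eq:bochner}, this gives
\[
L(K\otimes K)=4F\circ F-\nabla^2V .
\]
\item Since $\dv K=0$, we have $\beta(K\otimes K)=\nabla_KK-\frac12dV=-dV$. Using $\Delta V=2|F|^2$,
\[
P(K\otimes K)=4F\circ F+\nabla^2V=4T+\tfrac12(\Delta V)g+\nabla^2V .
\]
\item For the conformal term, $L(Vg)=(\Delta V)g$ and $\beta(Vg)=\frac{2-n}2dV$. Hence
\[
P(Vg)=(\Delta V)g+(n-2)\nabla^2V .
\]
\item For $c=\frac3{2(n-1)}$, one has $\frac12-c=c(n-2)-1=\frac{n-4}{2(n-1)}$. So (2) and (3) give \eqref{eq:main}. By \eqref{eq:killing}, its right side has trace $(4-n)|F|^2+\frac{n-4}2\Delta V=0$.
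\item If $n=4$, then $F^\pm\circ F^\pm=\frac14|F^\pm|^2g$. Thus $T=2F^-\circ F^+$, and \eqref{eq:main4} follows.\qedhere
\end{enumerate}
\end{proof}

\end{document}
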